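# Optimal rates for kernel herding and for greedy points on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kernel herding builds an equal-weight quadrature rule by inserting each new node at a minimum of the current error potential. In dimension $d\ge2$, the best known error bound for infinite-dimensional kernels has been the Monte Carlo rate $N^{-1/2}$. We prove that on a closed manifold herding attains the optimal rate $N^{-s/d}$ for Sobolev kernels of order $s$, in a range containing $d/2<s\le(d+1)/2$. In particular, greedily maximizing the sum of distances on $\mathbb S^d$ gives $L^2$ cap discrepancy of the optimal order $N^{-1/2-1/(2d)}$. We also prove that the error is $o(N^{-1/2})$ for every continuous spectral kernel, including the periodized Gaussian.

## 1. Introduction

Let $M$ be a smooth compact connected Riemannian manifold without boundary, of dimension $d$, with normalized volume $\sigma$. Let $\mu=f\sigma$ be a probability measure with $f$ smooth and positive. Let $(e_i)$ be a real orthonormal basis of $L^2(\sigma)$ with $-\Delta e_i=\xi_i^2e_i$ and $0=\xi_0<\xi_1\le\cdots$.

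A *spectral kernel* is a continuous function
$$K(x,y)=\kappa_0+\sum_{i\ge1}\kappa_ie_i(x)e_i(y),\qquad \kappa_0\in\mathbb R,\quad\kappa_i>0\ \ (i\ge1).$$
It is a *Sobolev kernel of order* $s>d/2$ if $\kappa_i=\kappa(\xi_i)$ for $i\ge1$, where $\kappa$ is smooth and positive on $(0,\infty)$ and
$$\kappa(\xi)\ge c\,\xi^{-2s},\qquad|\kappa^{(j)}(\xi)|\le C_j\,\xi^{-2s-j}\qquad(\xi\ge1,\ j\ge0).$$
We then write $\alpha=2s-d$. The Matérn kernels $\kappa(\xi)=(a^2+\xi^2)^{-s}$ are examples. On the torus, the Matérn kernel with $\alpha=1$ is the periodized Laplace kernel.

For a signed measure $\nu$ of mass zero, put $\|\nu\|_K^2=\iint K\,d\nu\,d\nu=\sum_{i\ge1}\kappa_i\hat\nu(i)^2$. The worst-case quadrature error, or maximum mean discrepancy, of nodes $x_1,\dots,x_N$ is
$$\mathrm{MMD}_N=\Big\|\frac1N\sum_{i\le N}\delta_{x_i}-\mu\Big\|_K .$$
Fix a signed measure $\nu_0$ of mass zero and define
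$$\nu_n=\nu_0+\sum_{i\le n}\delta_{x_i}-n\mu,\qquad w_n=\int K(\cdot,y)\,d\nu_n(y),\qquad E_n=\|\nu_n\|_K^2 .$$
Then $N\cdot\mathrm{MMD}_N\le\sqrt{E_N}+\sqrt{E_0}$. *Kernel herding* chooses $x_{n+1}\in\arg\min w_n$, with ties broken arbitrarily. The choices $\nu_0=0$ and $\nu_0=\sigma-\mu$ give its two usual normalizations [1, 9].

### Previous results

**Herding.** Chen, Welling and Smola [9] proved $\mathrm{MMD}_N=O(1/N)$ under an interior-point condition. Bach, Lacoste-Julien and Obozinski [1] identified herding as a conditional gradient method and showed that this condition fails in infinite dimensions. The remaining guarantee is $O(N^{-1/2})$. Whether herding does better than Monte Carlo has remained open; see [14, 15]. Faster rates are known for other algorithms, such as kernel thinning [12].

**The circle.** Optimal bounds from a one-point start follow from the van der Corput structure of the sequence [13]. Brown and Steinerberger [8] asked about arbitrary starts. Denktaş [11] recently proved the optimal bound $E_N=O(\log N)$ for the Bernoulli kernel and related kernels, with uniform target. His chord argument is one-dimensional.

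**The sphere.** For the greedy sum-of-distances sequence on $\mathbb S^d$, Bilyk, Mastrianni, Matzke and Steinerberger [4] proved that the $L^2$ cap discrepancy is $O(N^{-1/2})$. They gave numerical evidence for a rate at or near $N^{-3/4}$ on $\mathbb S^2$, and left optimality open for $d\ge2$. Optimal greedy energy bounds are known for the singular kernels $\|x-y\|^{-a}$ with $a>0$ and $d-2\le a<d$ [3]. Explicit point sets on $\mathbb S^2$ with optimal $L^2$ cap discrepancy were found recently by Beltrán, Marzo and Ortega-Cerdà [2]. Those sets are not nested.

### New results

For an arbitrary sequence $(x_n)$, define the insertion errors
$$\varepsilon_n=w_n(x_{n+1})-\min w_n,\qquad Z_N=E_0+\sum_{n<N}\varepsilon_n .$$
For herding, $Z_N=E_0$. Put $\alpha_d=1+\sqrt{d^2+1}-d$, so that $1<\alpha_d\le\sqrt5-1$.

**Theorem A.** *Let $d\ge2$ and let $K$ be a Sobolev kernel with $0<\alpha<\alpha_d$. There is $C=C(M,K,\mu)$ such that every sequence satisfies*
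$$E_N\le C\big(N^{1-\alpha/d}+Z_N\big)\qquad\text{for all }N\ge1 .$$
*In particular, kernel herding satisfies $\mathrm{MMD}_N=O(N^{-s/d})$.*

This order is optimal among all $N$-point rules, by the standard bump-function argument. Among $2N$ disjoint balls of radius $\asymp N^{-1/d}$, at least $N$ contain no node. A sum of bumps on these balls has integral $\gtrsim1$ and $H^s$ norm $\lesssim N^{s/d}$.

**Corollary B.** *Let $d\ge2$ and $0<\alpha<\alpha_d$. Start from any $m$ points of $\mathbb S^d\subset\mathbb R^{d+1}$, and for $n\ge m$ let $x_{n+1}$ maximize $\sum_{i\le n}\|x-x_i\|^\alpha$. Then*
$$N^2\iint\|x-y\|^\alpha d\sigma\,d\sigma-\sum_{i,j\le N}\|x_i-x_j\|^\alpha\le C_{d,\alpha}\big(N^{1-\alpha/d}+m^2\big).$$
*For $\alpha=1$, the $L^2$ spherical cap discrepancy of the first $N$ points has the optimal order $N^{-1/2-1/(2d)}$.*

*Proof.* The kernel $-\|x-y\|^\alpha$ acts on spherical harmonics of degree $l\ge1$ by $c_{d,\alpha}\Gamma(l-\alpha/2)/\Gamma(l+d+\alpha/2)$, with $c_{d,\alpha}>0$ (see [5]). Since $\xi^2=l(l+d-1)$, Stirling's expansion shows that it is a Sobolev kernel of order $(d+\alpha)/2$. Apply Theorem A with $\mu=\sigma$, $\nu_0=0$ and $Z_N\le2^\alpha m^2$. For $\alpha=1$, Stolarsky's principle [16] says that the squared $L^2$ cap discrepancy equals $c_dE_N/N^2$. ∎

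**Theorem C.** *For every $d\ge1$ and every spectral kernel, herding satisfies $\mathrm{MMD}_N=o(N^{-1/2})$. Moreover:*

1. *For every Sobolev kernel, $\mathrm{MMD}_N^2=O(N^{-1-\beta/(2s+d+\beta)})$. Here $\beta=\min(\alpha,2)$ if $\alpha\ne2$, and $\beta\in(0,2)$ is arbitrary if $\alpha=2$.*
2. *For the heat kernel $\kappa_i=e^{-a\xi_i^2}$, $\mathrm{MMD}_N^2=O(1/(N\log N))$.*

We do not determine the exact rate for $\alpha\ge\alpha_d$, and we do not treat boundaries or noncompact spaces. Some restriction on $s$ in Theorem A is necessary. Since $\|\nu_{N+1}-\nu_N\|_K$ is bounded below, no sequence has $\mathrm{MMD}_N=O(N^{-s/d})$ when $s>d$.

### The idea

The herding step resembles the insertion principle of Bredies, Carioni, Fanzon and Romero [6], which builds on the Frank–Wolfe method and on [7]. One inserts an extremal point that optimizes the dual variable, and this atom is then optimal against every element of the convex set. Their atoms are curves, while ours are Dirac masses. Testing the atom against the solution, as in their primal–dual gap estimate, gives $E_N=O(N)$.

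We also test the atom against its own heat-smoothed copies. This gives a gap at each scale, which controls the local oscillation of $w_n$ and dissipates a high-frequency part of the energy. That already proves Theorem C (§2). For Theorem A, we localize these inequalities (§3) and show that the dissipation cannot concentrate on small sets (§4). We then follow the energy backwards in time to finer and finer scales (§5).

## 2. One energy inequality for each scale

Rescale the metric so that $\operatorname{diam}M=1$. Write $|x-y|$ for the geodesic distance and $B(x,r)$ for the closed ball, so that $\sigma(B(x,r))\asymp r^d$ for $r\le1$. Unmarked integrals and operator kernels refer to $\sigma$. Constants depend only on $M,K,\mu$ and on fixed exponents.

Fix $N$. All times below lie in $\{0,\dots,N\}$. Put
$$Z=Z_N,\qquad W=\max_{n\le N}E_n .$$
We shall bound $W$, so we may assume $W\ge C_*(1+Z)$ for a large constant $C_*$. It is chosen last, and no other constant in the argument depends on it.

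Let $v_n=w_n-\min w_n\ge0$ and $h_n=\int v_n$. When discussing the step from $n$ to $n+1$, we write $x=x_{n+1}$, so that $v_n(x)=\varepsilon_n$. Expanding the square gives
$$E_{n+1}-E_n=2\varepsilon_n-2\int v_n\,d\mu+\|\delta_x-\mu\|_K^2. \tag{1}$$
The last term is at most a constant $C_0$, and $\int v_n\,d\mu\gtrsim h_n$. Hence, for every interval $I$ of steps,
$$\sum_{n\in I}h_n\lesssim W+|I|,\qquad\text{and}\qquad\sum_{n<N}h_n\lesssim Z+N. \tag{2}$$

The first lemma is a variant of observations in [8, 11].

**Lemma 1.** *There is a time $n_0$ with $E_{n_0}\ge W/2$ and $h_{n_0}\lesssim1$.*

*Proof.* Let $E_n=W$ and $j=\lfloor W/(4C_0)\rfloor\ge1$. By (1), $E_m\ge W-C_0j-2Z\ge W/2$ whenever $\max(0,n-j)\le m\le n$. Since $E_0<W/2$, this forces $n>j$. Sum (1) over the $j$ steps before time $n$ and use $E_{n-j}\le E_n$. This gives $\sum_{n-j\le k<n}h_k\lesssim j+Z\lesssim j$, so one of these times works. ∎

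Let $\mathsf D=\sqrt{-\Delta}$. Fix a smooth real function $\varphi$ supported in $[\xi_1/2,\xi_1]$ with $\int_0^\infty\varphi(t)^2\,dt/t=1$. For $0<\rho\le1$ define
$$q(\xi)=\int_0^\infty e^{-\xi^2/t^2}\varphi(t)^2\frac{dt}t,\qquad Q_\rho=q(\rho\mathsf D).$$
Then $1-q(\xi)\asymp\min(1,\xi)^2$. The operator $Q_\rho$ is an average of heat operators at times $\asymp\rho^2$. It is therefore symmetric and Markov, and $\|f-Q_\rho f\|_\infty\lesssim\rho^2$. The standard Gaussian bounds for the heat kernel give
$$\rho^{-d}\mathbf 1_{|x-y|\le\rho}\lesssim Q_\rho(x,y)\lesssim\rho^{-d}e^{-c|x-y|^2/\rho^2}. \tag{3}$$
On the diagonal they give $\sum_{\xi_i\le1/\rho}e_i(x)^2\lesssim\rho^{-d}$.

Define
$$E_n^\rho=\sum_{i\ge1}(1-q(\rho\xi_i))\,\kappa_i\hat\nu_n(i)^2\in[0,E_n],$$
$$V(\rho)=\sup_x\sum_{i\ge1}\min(1,\rho\xi_i)^2\kappa_ie_i(x)^2,\qquad L(\rho)=\sup_x\sum_{0<\xi_i\le1/\rho}\kappa_i^{-1}e_i(x)^2 .$$
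For a Sobolev kernel, summing over dyadic frequency ranges gives $V(\rho)\lesssim\rho^\beta$ and $L(\rho)\lesssim\rho^{-2s-d}$, with $\beta$ as in Theorem C.

**Lemma 2.** *For $0<\rho\le1$,*
$$E^\rho_{n+1}-E^\rho_n\le2\varepsilon_n-2Q_\rho v_n(x)+C\rho^2h_n+CV(\rho).$$

*Proof.* Expand the quadratic form. The term that is quadratic in $\delta_x-\mu$ is $O(V(\rho))$. Since $Q_\rho1=1$, the cross term is
$$2\int(v_n-Q_\rho v_n)\,d(\delta_x-\mu)=2\varepsilon_n-2Q_\rho v_n(x)-2\int v_n\,(f-Q_\rho f).$$
The last integral is $O(\rho^2h_n)$ because $v_n\ge0$. ∎

*Proof of Theorem C.* Sum Lemma 2 over $n<n_0$, using (2), $Q_\rho v_n\ge0$ and $V(\rho)\gtrsim\rho^2$. This gives $E^\rho_{n_0}\lesssim Z+NV(\rho)$, which controls the frequencies $\xi_i>1/\rho$ in $E_{n_0}$.

For $i\ge1$ we have $\hat v_n(i)=\kappa_i\hat\nu_n(i)$. By Minkowski's inequality, the remaining frequencies contribute at most $L(\rho)h_{n_0}^2$. Lemma 1 now gives
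$$W\lesssim1+Z+NV(\rho)+L(\rho)\qquad(0<\rho\le1).$$

By Mercer's theorem, $\sum\kappa_ie_i(x)^2$ converges uniformly, so $V(\rho)\to0$ as $\rho\to0$. Thus $E_N=o(N)$. For part 1, take $\rho=N^{-1/(2s+d+\beta)}$. For part 2, use $V(\rho)\lesssim\rho^2$ and $L(\rho)\lesssim\rho^{-d}e^{a/\rho^2}$, and take $\rho^2=2a/\log N$. ∎

## 3. Localization

From now on we assume the hypotheses of Theorem A. In particular $\alpha<2\le d<2s$. Put
$$\mathcal D=\{1,\tfrac12,\tfrac14,\dots\},\qquad p_r(x,y)=r^{-d}(1+|x-y|/r)^{-2d-2s-1}.$$
Sums over $t$ always run over $\mathcal D$.

We use the standard localization theorem for spectral multipliers [10, §3]. There is an integer $j$ such that, for smooth $\chi$ supported in $[\xi_1/2,\xi_1]$ and $0<r\le1$,
$$|\chi(r\mathsf D)(x,y)|\lesssim\|\chi\|_{C^j}\,p_r(x,y). \tag{4}$$
By the hypotheses on $\kappa$, each fixed real power of $\xi\mapsto r^{-2s}\kappa(\xi/r)$ is bounded in $C^j([\xi_1/2,\xi_1])$, uniformly in $r\le1$.

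Define
$$U_n=\kappa(\mathsf D)^{1/2}\nu_n,\qquad u_{r,n}=\varphi(r\mathsf D)U_n,$$
$$a_\rho(r)=1-e^{-\rho^2/r^2},\qquad g_{\rho,n}=\int_0^1a_\rho(r)\,u_{r,n}^2\frac{dr}r .$$
For $\xi\ge\xi_1$, a change of variables gives $\int_0^1\varphi(r\xi)^2dr/r=1$ and $\int_0^1a_\rho(r)\varphi(r\xi)^2dr/r=1-q(\rho\xi)$. Therefore
$$\|U_n\|_2^2=\int_0^1\|u_{r,n}\|_2^2\frac{dr}r=E_n,\qquad\int g_{\rho,n}=E_n^\rho .$$
Parseval's identity also gives
$$\|u_{r,n}\|_2\lesssim\sqrt W,\qquad\|Q_r\nu_n\|_2\lesssim r^{-s}\sqrt W. \tag{5}$$

One step changes $u_{r,n}$ essentially only near the new point:
$$|u_{r,n+1}-u_{r,n}|\lesssim r^sp_r(x,\cdot). \tag{6}$$
For the contribution of $\delta_x$, this is (4). The contribution of $\mu$ equals $\varphi(r\mathsf D)\kappa(\mathsf D)^{1/2}\mathsf D^{-2k}(-\Delta)^kf$, which is $O(r^{s+2k})$ for every $k$, again by (4). This suffices because $p_r\gtrsim r^{d+2s+1}$ everywhere.

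For $0<\rho\le1$, define the *gap at scale $\rho$* by
$$o_\rho(n)=\rho^\alpha+\rho^{-d}\int_{B(x_{n+1},\rho)}v_n .$$
Lemma 2 and (3) give
$$E^\rho_{n+1}-E_n^\rho\le2\varepsilon_n-c\,o_\rho(n)+C\rho^\alpha+C\rho^2o_1(n). \tag{7}$$
Since $v_n\ge0$, the gaps control the size of the error near the new point.

**Lemma 3.** *Let $0<r\le1$ and $P_{r,n}=r^\alpha+r^s|u_{r,n}|+r^{2s}|Q_r\nu_n|$. For every bounded measurable $G\ge0$,*
$$\int G\,p_r(x,\cdot)\,P_{r,n}\lesssim\sum_{t\ge r}(r/t)^{2s}\,o_t(n)\sup_{B(x,t)}G .$$

*Proof.* We first show that $r^su_{r,n}$ and $r^{2s}Q_r\nu_n$ both have the form $\mathcal Bw_n$, where $\mathcal B1=0$ and
$$|\mathcal B(y,z)|\lesssim r^{-d}(1+|y-z|/r)^{-d-2s}. \tag{8}$$
For the first, take $\mathcal B=r^s\varphi(r\mathsf D)\kappa(\mathsf D)^{-1/2}$ and use (4). For the second, take
$$\mathcal B=\int_0^1r^{2s}q(r\mathsf D)\kappa(\mathsf D)^{-1}\varphi(t\mathsf D)^2\frac{dt}t .$$
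By (4), $|\mathcal B(y,z)|\lesssim\int_0^1(r/t)^{2s}e^{-cr^2/t^2}p_t(y,z)\,dt/t$. Using $p_t\le t^{-d}$ bounds this by $Cr^{-d}$. Dropping the exponential instead bounds it by $Cr^{2s}|y-z|^{-d-2s}$. This proves (8).

In both cases, $|\mathcal Bw_n(y)|\le\int|\mathcal B(y,z)|\,v_n(z)\,d\sigma(z)$. Given $y$ and $z$, let $t\in\mathcal D$ be minimal with $t\ge\max(r,|x-y|,|x-z|)$. Then $t/r\le2(1+|x-y|/r)(1+|y-z|/r)$, so
$$p_r(x,y)\,|\mathcal B(y,z)|\lesssim(r/t)^{2s}\,t^{-d}\cdot r^{-d}(1+|x-y|/r)^{-d-1}.$$
Multiply by $G(y)v_n(z)$, integrate over $y,z\in B(x,t)$, and sum over $t$. The factor after the dot has bounded integral in $y$, so we obtain the claimed bound for these two terms.

For the term $r^\alpha$, let $t\in\mathcal D$ be minimal with $t\ge\max(r,|x-y|)$. Then use $r^\alpha\le o_t(n)$ and $p_r(x,y)\lesssim(r/t)^{2s}r^{-d}(1+|x-y|/r)^{-d-1}$. ∎

Write $S[R]=\{y:\operatorname{dist}(y,S)\le R\}$. An *$R$-cutoff for $S$* is a $(2/R)$-Lipschitz function $\omega:M\to[0,1]$ that vanishes outside $S[R]$.

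**Lemma 4.** *Let $0<\rho\le R\le1$ and let $\omega$ be an $R$-cutoff for $S$. Put $\pi_t=\min(1,\rho/t)^2\min(1,t/R)$. Then*
$$\int\omega\,(g_{\rho,n+1}-g_{\rho,n})\le\omega(x)\big(2\varepsilon_n-c\,o_\rho(n)+C\rho^\alpha\big)+C\sum_t\pi_t\,o_t(n)\,\mathbf 1_{S[R+t]}(x).$$

*Proof.* Write $\omega=\omega(x)+(\omega-\omega(x))$. Apply (7) to the constant part. Its last term is absorbed by the summand $t=1$, since $\pi_1=\rho^2$.

For the other part, (6) and $r^{2s}p_r\le r^\alpha$ give
$$|u_{r,n+1}^2-u_{r,n}^2|\lesssim p_r(x,\cdot)P_{r,n}.$$
Apply Lemma 3 with $G=|\omega-\omega(x)|$, for which
$$\sup_{B(x,t)}G\le2\min(1,t/R)\,\mathbf 1_{S[R+t]}(x).$$
Finally integrate against $a_\rho(r)\,dr/r$. Since $a_\rho(r)\le\min(1,\rho/r)^2$ and $2s>2$, we have $\int_0^ta_\rho(r)(r/t)^{2s}dr/r\lesssim\min(1,\rho/t)^2$. ∎

## 4. The gaps cannot concentrate on small sets

In this section $T>0$, and $I=\{m,\dots,n-1\}$ is any interval of steps with $n-m\le T$. For Borel $S\subset M$ and $0<\rho\le1$, put
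$$\mathcal O_\rho(S)=\sum_{k\in I}o_\rho(k)\,\mathbf 1_S(x_{k+1}),\qquad\theta_\rho(S)=\sigma(S[\rho])+\frac W{T^2\rho^{2s}} .$$
Taking a maximal $2\rho$-separated subset of $S$ shows that $\sigma(S[R])\lesssim(R/\rho)^d\sigma(S[\rho])$ for $R\ge\rho$. Hence, for $R\ge\rho$ and $0<t\le1$,
$$\theta_t(S[R+t])\lesssim\Big(\frac{\max(R,t)}\rho\Big)^d\max(1,\rho/t)^{2s}\,\theta_\rho(S). \tag{9}$$

The quantity $\theta_\rho(S)$ controls the number of insertions in $S$:
$$\#\{k\in I:x_{k+1}\in S\}\lesssim T\,\theta_\rho(S). \tag{10}$$
Indeed, $Q_\rho\mathbf 1_{S[\rho]}\gtrsim1$ on $S$ by (3). Writing $\theta=\theta_\rho(S)$ and using (5),
$$\sum_{k\in I}Q_\rho\mathbf 1_{S[\rho]}(x_{k+1})=|I|\int_{S[\rho]}Q_\rho f+\int_{S[\rho]}Q_\rho(\nu_n-\nu_m)\lesssim T\theta+\sqrt{\theta W}\rho^{-s}\lesssim T\theta .$$

Let $b=\min(1,2-\alpha)$. Let $(H_\gamma)$ denote the statement
$$\mathcal O_\rho(S)\lesssim W+T\rho^\alpha\theta_\rho(S)^\gamma\qquad\text{for all }T,\ I,\ \rho,\ S .$$
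Summing (7) over $I$ and using (2) proves $(H_0)$.

**Lemma 5.** *Assume $(H_\gamma)$ for some $0\le\gamma<b/d$. Let $\Lambda\ge2$ and $R=\Lambda\rho\le1$. Let $\omega$ be an $R$-cutoff for $S$, and put $\theta=\theta_\rho(S)$. Then*
$$\begin{aligned}&\int\omega\,(g_{\rho,n}-g_{\rho,m})+c\sum_{k\in I}\omega(x_{k+1})\,o_\rho(k)\\&\qquad\le2\sum_{k\in I}\omega(x_{k+1})\,\varepsilon_k+\frac{CW}\Lambda+CT\rho^\alpha\big(\Lambda^d\theta+\Lambda^{d\gamma-b}(\log\Lambda)\,\theta^\gamma\big).\end{aligned}$$

*Proof.* Sum Lemma 4 over $I$. By (9) and (10), the terms $C\rho^\alpha\omega(x_{k+1})$ contribute $O(T\rho^\alpha\Lambda^d\theta)$. By $(H_\gamma)$ and (9),
$$\sum_t\pi_t\,\mathcal O_t(S[R+t])\lesssim W\sum_t\pi_t+T(\Lambda^d\theta)^\gamma\sum_t\pi_t\,t^\alpha\max(1,t/R)^{d\gamma}\max(1,\rho/t)^{2s\gamma}.$$
The summands of the two sums on the right are as follows.

| Range | First sum | Second sum |
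|---|---|---|
| $t\le\rho$ | $t/R$ | $\rho^\alpha\Lambda^{-1}(t/\rho)^{1+\alpha-2s\gamma}$ |
| $\rho<t\le R$ | $\rho^2/(tR)$ | $\rho^\alpha\Lambda^{-1}(t/\rho)^{\alpha-1}$ |
| $t>R$ | $\rho^2/t^2$ | $\rho^\alpha\Lambda^{\alpha-2}(t/R)^{\alpha-2+d\gamma}$ |

The first sum is $O(1/\Lambda)$. Since $2s\gamma<1+\alpha$ and $d\gamma<2-\alpha$, the second is $O(\rho^\alpha\Lambda^{-b}\log\Lambda)$. ∎

**Proposition 6.** *$(H_\gamma)$ holds for every $0\le\gamma<b/d$.*

*Proof.* We show that $(H_\gamma)$ implies $(H_{\gamma'})$ whenever $0\le\gamma'<(\gamma+b/d)/2$. Finitely many iterations starting from $(H_0)$ then prove the claim.

Let $S\ne\emptyset$ and $\theta=\theta_\rho(S)$. By $(H_0)$, we may assume that $\theta$ is smaller than a fixed small constant. Take $\Lambda=\theta^{-1/(2d)}\ge2$. Since $\theta\gtrsim\rho^d$, we have $R=\Lambda\rho\lesssim\theta^{1/(2d)}$, and so $R\le1$.

Apply Lemma 5 to $\omega=(1-\operatorname{dist}(\cdot,S)/R)_+$, which equals $1$ on $S$. Using $g_{\rho,n}\ge0$, $\int g_{\rho,m}\le W$ and $Z\le W$, we get
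$$\mathcal O_\rho(S)\lesssim W+T\rho^\alpha\big(\theta^{1/2}+\theta^{(\gamma+b/d)/2}\log(1/\theta)\big).$$
As $\gamma'<b/d\le1/2$, this gives $(H_{\gamma'})$. ∎

So far we control the error near a point only at times when a node is inserted there. A summation by parts turns this into control over all times.

**Lemma 7.** *For $0\le\gamma<b/d$ and $0<r\le1$,*
$$\sum_{k\in I}\int_Sr^s|u_{r,k}|\lesssim W+Tr^\alpha\theta_r(S)^\gamma .$$

*Proof.* Put $G_k=\mathbf 1_S\,r^s|u_{r,k}|$, $Y_k=Q_r\nu_k$ and $J_k=\int G_kY_k$. By (5), $|J_k|\lesssim W$. Since $Y_{k+1}-Y_k=Q_r(x_{k+1},\cdot)-Q_rf$,
$$\int G_k\,Q_rf=J_k-J_{k+1}+\int G_k\,Q_r(x_{k+1},\cdot)+\int(G_{k+1}-G_k)\,Y_{k+1}.$$
The left side is at least $(\min f)\int G_k$. By (3), (6) and $|Y_{k+1}|\le|Y_k|+Cr^{-d}$, the last two integrals are $O\big(\int_Sp_r(x_{k+1},\cdot)P_{r,k}\big)$.

Sum over $k$, and apply Lemma 3 with $G=\mathbf 1_S$, then Proposition 6 and (9):
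$$\sum_{k\in I}\int G_k\lesssim W+\sum_{t\ge r}(r/t)^{2s}\mathcal O_t(S[t])\lesssim W+Tr^\alpha\theta_r(S)^\gamma\sum_{t\ge r}(r/t)^{2s-\alpha-d\gamma}.$$
The last exponent is $d(1-\gamma)>0$. ∎

## 5. Proof of Theorem A

### Parameters

For $0<\alpha<2$, the condition $\alpha<\alpha_d$ is equivalent to $(d+\alpha)b>\alpha d$. We can therefore fix $\gamma<b/d$ with $2s\gamma>\alpha$. Put
$$\vartheta=\min(1,2s\gamma-\alpha),\qquad A=2d+4s+2,\qquad\lambda=\frac\vartheta{6A}.$$
For $\ell\in\mathcal D$ and $0<r\le1$, define
$$T_\ell=\sqrt W\,\ell^{-s},\qquad\eta_\ell=\big(W\ell^{\,d-\alpha}\big)^{-1/2},\qquad\Lambda_{\ell,r}=\Big(\frac r{\eta_\ell\,\ell}\Big)^\lambda,\qquad\tau_\ell(r)=\frac{T_\ell\,r^s}{\Lambda_{\ell,r}} .$$
Note that $T_\ell\,\ell^\alpha=\eta_\ell W$ and $\tau_{\ell/2}\asymp\tau_\ell$. Let
$$F_\ell(n)=\int_0^1\!\!\int_Mu_{r,n}(y)^2\,\mathbf 1\big[\,r\le\ell\ \text{ or }\ |u_{r,n}(y)|>\tau_\ell(r)\,\big]\,d\sigma(y)\frac{dr}r .$$
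This is the part of $E_n$ that lies at fine scales or has large amplitude. The next lemma shows that, by going back in time, we can halve $\ell$ and lose little of it.

**Lemma 8.** *Suppose that $\ell\in\mathcal D$, $\ell\le W^{-1/(4s)}$ and $\eta_\ell^\lambda\le1/2$.*

1. *If $n\le T_\ell$, then $F_\ell(n)\le E_0+2\sum_{k<n}\varepsilon_k+C\eta_\ell^\lambda W$.*
2. *If $n>T_\ell$, there is $m<n$ with $F_\ell(n)\le F_{\ell/2}(m)+2\sum_{m\le k<n}\varepsilon_k+C\eta_\ell^\lambda W$.*

*Proof.* Write $T=T_\ell\ge1$, $\eta=\eta_\ell$ and $\Lambda_r=\Lambda_{\ell,r}$. We use §4 with this value of $T$. For $r\ge\ell/2$ we have $\Lambda_r\ge1$ and
$$Tr^\alpha(\ell/r)^{2s\gamma}=W\eta\,(\ell/r)^{2s\gamma-\alpha}\lesssim W(\eta\ell/r)^\vartheta\le W\Lambda_r^{-A}. \tag{11}$$
In this proof $t$ ranges over $\mathcal D\cap[\ell,1]$. Thus $\Lambda_t\ge\Lambda_\ell=\eta^{-\lambda}\ge2$ and $\sum_t\Lambda_t^{-1}\lesssim\eta^\lambda$.

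*Step 1: the sets of large amplitude.* Put $X_\ell=M$. For $t>\ell$, put
$$X_t=\{y:\ |u_{r,n}(y)|>\tau_\ell(r)\text{ for some }r\in(t/2,t]\}.$$
By (4) and Cauchy–Schwarz, $u_{r,n}(y)^2\lesssim\int p_r(y,\cdot)U_n^2$. Also $p_r(y,\cdot)\asymp p_t(y',\cdot)$ when $r\in(t/2,t]$ and $|y-y'|\le2t$. Hence $\int p_t(y',\cdot)U_n^2\gtrsim\tau_\ell(t)^2$ for every $y'\in X_t[t]$.

Integrating in $y'$ gives $\sigma(X_t[t])\lesssim W/\tau_\ell(t)^2$. Since $W/(T^2t^{2s})=(\ell/t)^{2s}$, we obtain
$$\theta_t(X_t)\lesssim\Lambda_t^2(\ell/t)^{2s}. \tag{12}$$
This also holds for $t=\ell$.

Put $\rho_t=\Lambda_tt$ and $R_t=\Lambda_t^2t$. We claim that $R_t\le1$ whenever $X_t\ne\emptyset$. In that case (12) gives $t^{4s}\le t^{d+2s}\lesssim\Lambda_t^2\ell^{2s}$, so $t\lesssim\Lambda_t\sqrt\ell$. Moreover $\eta\ge W^{-1/2}\ge\ell^{2s}$, so $\Lambda_t\le\ell^{-(2s+1)\lambda}\le\ell^{-1/12}$. Therefore $R_t\lesssim\ell^{1/4}\le W^{-1/(16s)}$, and the claim holds when $C_*$ is large.

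*Step 2: an energy adapted to these sets.* Define
$$\zeta_t=\big(1-\operatorname{dist}(\cdot,X_t)/R_t\big)_+,\qquad\psi_t=\max_{t'\ge t}\zeta_{t'},\qquad\omega_t=\psi_t-\psi_{2t},$$
with $\zeta_t=0$ if $X_t=\emptyset$, and $\psi_2=0$. Since $R_t$ increases with $t$, both $\psi_t$ and $\psi_{2t}$ are $(1/R_t)$-Lipschitz. Also $0\le\omega_t\le\zeta_t$. So $\omega_t$ is an $R_t$-cutoff for $X_t$, and $\sum_t\omega_t=\psi_\ell=1$.

Keep these functions fixed. For any time $k$, put
$$\Phi(k)=\sum_t\int\omega_t\,g_{\rho_t,k}=\int_0^1\!\!\int_M\Omega(y,r)\,u_{r,k}(y)^2\,d\sigma(y)\frac{dr}r,$$
where $\Omega(y,r)=\sum_t\omega_t(y)\,a_{\rho_t}(r)\in[0,1]$.

If $(y,r)$ is counted in $F_\ell(n)$, then $y\in X_t$ for some $t\ge r$. Then $\sum_{t'\ge t}\omega_{t'}(y)=1$, and $\rho_{t'}\ge\Lambda_\ell\,r$ for all $t'\ge t$. So $\Omega(y,r)\ge1-e^{-\Lambda_\ell^2}\ge1-\eta^\lambda$. It follows that
$$F_\ell(n)\le\Phi(n)+\eta^\lambda W. \tag{13}$$

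*Step 3: $\Phi$ grows little in $T$ steps.* Let $0\le m\le n$ with $n-m\le T$. Apply Lemma 5 to each nonzero $\omega_t$, with $\rho=\rho_t$ and $\Lambda=\Lambda_t$. By (9) and (12), $\theta_{\rho_t}(X_t)\lesssim\Lambda_t^{d+2}(\ell/t)^{2s}$. Also $\rho_t^\alpha\le\Lambda_t^2t^\alpha$. So the last two terms in Lemma 5 are at most a constant times
$$\frac W{\Lambda_t}+\Lambda_t^{2d+4}\,Tt^\alpha(\ell/t)^{2s\gamma}\lesssim\frac W{\Lambda_t},$$
where we used (11) and $A\ge2d+5$. Summing over $t$ and using $\sum_t\omega_t=1$ gives
$$\Phi(n)\le\Phi(m)+2\sum_{m\le k<n}\varepsilon_k+C\eta^\lambda W. \tag{14}$$
If $n\le T$, take $m=0$. Since $\Phi(0)\le E_0$, (13) and (14) prove part 1.

*Step 4: choosing a good earlier time.* Now let $n>T$. For $\ell/2<r\le1$, put
$$S_r=\bigcup_{t:\,R_t\ge r}X_t[R_t].$$
If $y\notin S_r$, then every $t$ with $\omega_t(y)>0$ has $R_t<r$, and so $a_{\rho_t}(r)\le\Lambda_t^{-2}\le\eta^\lambda$. Thus $\Omega(y,r)\le\eta^\lambda+\mathbf 1_{S_r}(y)$.

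A pair $(y,r)$ that is not counted in $F_{\ell/2}(m)$ has $r>\ell/2$ and $|u_{r,m}(y)|\le\tau_{\ell/2}(r)\lesssim Tr^s/\Lambda_r$. Hence, for every $m$,
$$\Phi(m)\le F_{\ell/2}(m)+\eta^\lambda W+CT\int_{\ell/2}^1\frac1{\Lambda_r}\Big(\int_{S_r}r^s|u_{r,m}|\Big)\frac{dr}r. \tag{15}$$

By (12),
$$\sigma(S_r[r])\le\sum_{t:\,R_t\ge r}\sigma(X_t[2R_t])\lesssim\sum_{t:\,R_t\ge r}\Lambda_t^{2d+2}(\ell/t)^{2s}.$$
The terms decrease geometrically as $t$ increases, because $(2d+2)\lambda<2s$. The smallest $t$ in the sum satisfies $r/\Lambda_t^2\le t<2r$. Therefore
$$\theta_r(S_r)\lesssim\Lambda_r^A(\ell/r)^{2s},$$
and (11) gives $Tr^\alpha\theta_r(S_r)^\gamma\lesssim W$.

Let $I=\{n-\lfloor T\rfloor,\dots,n-1\}$, so that $|I|\ge T/2$. By Lemma 7, the average over $m\in I$ of the last term in (15) is at most
$$CW\int_{\ell/2}^1\Lambda_r^{-1}\frac{dr}r\lesssim\eta^\lambda W .$$
So some $m\in I$ satisfies $\Phi(m)\le F_{\ell/2}(m)+C\eta^\lambda W$. Together with (13) and (14), this proves part 2. ∎

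### Conclusion

Let $\ell_0$ be the largest element of $\mathcal D$ not exceeding $W^{-1/(4s)}$, and let $n_0$ be as in Lemma 1. Since $u_{r,n}=\varphi(r\mathsf D)\kappa(\mathsf D)^{-1/2}v_n$, (4) and Minkowski's inequality give $\|u_{r,n}\|_2\lesssim r^{-s-d/2}h_n$. As $d<2s$, for large $C_*$ we get
$$F_{\ell_0}(n_0)\ge\frac W2-C\ell_0^{-2s-d}\ge\frac W2-CW^{\frac12+\frac d{4s}}\ge\frac W3 .$$

Halving $\ell$ multiplies $\eta_\ell$ by $2^{(d-\alpha)/2}>1$. We can therefore fix a constant $\eta_*>0$, independent of $W$, such that $\eta_*^\lambda\le1/2$ and
$$C\sum_{\ell\in\mathcal D:\ \eta_\ell\le\eta_*}\eta_\ell^\lambda\le\frac18,$$
where $C$ is the constant of Lemma 8. For large $C_*$ we have $\eta_{\ell_0}\le\eta_*$, because $\eta_{\ell_0}\lesssim W^{-1/4}$. Let $\ell_1\le\ell_0$ be the smallest element of $\mathcal D$ with $\eta_{\ell_1}\le\eta_*$.

Starting at time $n_0$, apply Lemma 8 successively with $\ell=\ell_0,\ell_0/2,\dots,\ell_1$. Each time part 2 applies, continue from the earlier time $m$ that it provides. The intervals of steps that occur are disjoint. So if part 1 applied at any stage, we would obtain
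$$\frac W3\le F_{\ell_0}(n_0)\le2Z+\frac W8,$$
which is false for $C_*\ge16$.

Hence part 2 applies at every stage. At the last stage this gives $T_{\ell_1}<N$. By the minimality of $\ell_1$ we have $\eta_{\ell_1}\gtrsim1$, that is, $\ell_1^{-(d-\alpha)}\gtrsim W$. Therefore
$$N>\sqrt W\,\ell_1^{-s}\gtrsim W^{\frac12+\frac s{d-\alpha}}=W^{\frac d{d-\alpha}} .$$
So either $W<C_*(1+Z)$ or $W\lesssim N^{1-\alpha/d}$. This proves Theorem A. ∎

## References

1. F. Bach, S. Lacoste-Julien, G. Obozinski, *On the equivalence between herding and conditional gradient algorithms*, ICML 2012.
2. C. Beltrán, J. Marzo, J. Ortega-Cerdà, *A set of points with optimal $L^2$ spherical cap discrepancy*, arXiv:2609.27708.
3. D. Bilyk, L. Kryvonos, R. W. Matzke, E. Saff, *Energy, polarization, and separation of greedy sequences for Riesz and Green kernels*, arXiv:2604.14326.
4. D. Bilyk, M. Mastrianni, R. W. Matzke, S. Steinerberger, *Polarization and greedy energy on the sphere*, arXiv:2302.13067.
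5. J. S. Brauchart, E. B. Saff, I. H. Sloan, R. S. Womersley, *QMC designs: optimal order quasi Monte Carlo integration schemes on the sphere*, Math. Comp. 83 (2014).
6. K. Bredies, M. Carioni, S. Fanzon, F. Romero, *A generalized conditional gradient method for dynamic inverse problems with optimal transport regularization*, Found. Comput. Math. 23 (2023); arXiv:2012.11706.
7. K. Bredies, H. K. Pikkarainen, *Inverse problems in spaces of measures*, ESAIM Control Optim. Calc. Var. 19 (2013).
8. L. Brown, S. Steinerberger, *Positive-definite functions, exponential sums and the greedy algorithm: a curious phenomenon*, J. Complexity (2020); arXiv:1908.11228.
9. Y. Chen, M. Welling, A. Smola, *Super-samples from kernel herding*, UAI 2010; arXiv:1203.3472.
10. T. Coulhon, G. Kerkyacharian, P. Petrushev, *Heat kernel generated frames in the setting of Dirichlet spaces*, J. Fourier Anal. Appl. 18 (2012).
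11. K. B. Denktaş, *Logarithmic growth of Bernoulli energy for greedy sequences on the circle*, arXiv:2612.03754.
12. R. Dwivedi, L. Mackey, *Kernel thinning*, J. Mach. Learn. Res. 25 (2024).
13. F. Pausinger, *Greedy energy minimization can count in binary: point charges and the van der Corput sequence*, arXiv:1905.09641.
14. L. Pronzato, *Performance analysis of greedy algorithms for minimising a maximum mean discrepancy*, arXiv:2101.07564.
15. M. Rouault, R. Bardenet, M. Maïda, *Monte Carlo with kernel-based Gibbs measures: guarantees for probabilistic herding*, arXiv:2402.11736.
16. K. B. Stolarsky, *Sums of distances between points on a sphere. II*, Proc. Amer. Math. Soc. 41 (1973).
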